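\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\nx}[1]{\|#1\|_{X_0}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[A totally minimal action of $\F_2$]{A totally minimal action of the free group $\F_2$ on the Hilbert space and on the spaces $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A bounded operator is hypertransitive if each of its non-zero orbits is dense, that is, if it has no non-trivial invariant closed subset. We show that the free group $\F_2$ has a representation on the separable Hilbert space in which every element other than the identity is hypertransitive. The same is true on every separable Banach space containing a complemented copy of $\ell_p$, $1\le p<\infty$, or a copy of $c_0$. In particular, the Invariant Subspace and Subset Problems have a negative answer on every $\ell_p$, $1<p<\infty$. We also determine which compact sets are spectra of hypertransitive operators on these spaces.
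\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a bounded operator on a separable infinite-dimensional Banach space $X$. A vector $x$ is \emph{hypercyclic} for $T$ if $\{T^nx;\ n\ge0\}$ is dense in $X$, and $T$ is \emph{hypertransitive} if all non-zero vectors are hypercyclic. The Invariant Subset Problem on $X$ asks whether such an operator exists. The Invariant Subspace Problem is the corresponding question for the linear spans of the orbits.

The first operators without non-trivial invariant closed subspaces are due to Enflo \cite{En} and Read \cite{R1}. Hypertransitive operators were then constructed on $\ell_1$ by Read \cite{R2}, and on a large class of non-reflexive spaces by Grivaux and Roginskaya \cite{GR2}. On the Hilbert space, Grivaux and Roginskaya \cite{GR3} found two unitarily equivalent operators such that each non-zero vector is hypercyclic for at least one of them. These two operators define an action of the free semi-group $\F_2^+$ which is \emph{minimal}, in the sense that all its non-zero orbits are dense. They are not invertible, and the case of the free group was left open in \cite{GR3}.

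The situation changed in December 2026, when Claude (Anthropic) \cite{C}, inspired by OpenAI's solution of the hyperinvariant subspace problem \cite{O}, constructed an operator on $\ell_2$ without non-trivial invariant closed subspaces. We know this construction through the accounts in \cite{CCFH} and \cite{MG}. Mathur and Gupta \cite{MG} extended it to the non-atomic spaces $L^p$, $1<p<\infty$. Badea, Calderaro, Noor and Viana Reis \cite{BCNV} obtained Hilbert space operators without non-trivial invariant closed convex sets. They also report that Badea and Viana Reis, working with language models, have solved the Invariant Subset Problem on the Hilbert space, and that a Lean formalisation is available. We have not seen that construction, and we claim no priority for the existence of a single hypertransitive operator on the Hilbert space.

\medskip
We prove the following theorem.

\begin{theorem}\label{Th1}
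Let $X$ be a real or complex separable Banach space which contains a complemented copy of $\ell_p$ for some $1\le p<\infty$, or a copy of $c_0$. There exists a homomorphism $\rho:\F_2\to GL(X)$ such that $\rho(w)$ is hypertransitive for every $w\in\F_2\setminus\{1\}$.

If $X$ is complex, all the operators $\rho(w)-I$ can be taken quasinilpotent. If $X$ is the complex space $\ell_p$, $1<p<\infty$, the adjoints $\rho(w)^*$, $w\neq1$, can in addition be taken hypertransitive.
\end{theorem}

Thus, where \cite{GR3} gives for each non-zero vector one good operator out of two, here every non-trivial word in the two generators and their inverses is good for every non-zero vector. The action is \emph{totally minimal}: its restriction to each sub-semi-group other than $\{1\}$ is minimal. Looking at a single element, we obtain the following consequence.

\begin{corollary}\label{Cor}
On each of the spaces $\ell_p$ and $L^p[0,1]$, $1\le p<\infty$, $c_0$ and $C[0,1]$, there is an invertible operator $T$ such that neither $T$ nor $T^{-1}$ has a non-trivial invariant closed subset.
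\end{corollary}

As far as we know, even the Invariant Subspace Problem was open on $\ell_p$ for $1<p<\infty$, $p\ne2$. Our method also describes all the possible spectra.

\begin{theorem}\label{Th2}
Let $X$ be a complex space as in Theorem \ref{Th1}, for instance the Hilbert space. A compact set $\Sigma\subseteq\C$ is the spectrum of a hypertransitive operator on $X$ if and only if it is connected, is contained in the closed unit disc $\overline\D$, and meets the unit circle.
\end{theorem}

Our proofs use no result from the 2026 papers quoted above, but their architecture comes from \cite{C}. There, one builds a tower of nilpotent matrices, each close to a direct sum of copies of the previous one. Polynomials act almost independently on selected copies (the property called \emph{Split}) and carry one copy to another (\emph{Reach}). Passing from cyclic to hypercyclic vectors by making powers of $T$ imitate polynomials in $T$ is an idea of Read \cite{R2}; see also \cite{GR1}. We add two main ingredients. The first is a set of deformations of unipotent representations which work for all words of $\F_2$, commutators included. The second is a Lipschitz estimate which replaces the averaging argument of \cite{C}, and which allows us to complete the tower in a norm of $\ell_p$ type.

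Section \ref{Sec2} is finite-dimensional. In Section \ref{Sec3} we construct the operators on $\ell_p$ and $c_0$. In Section \ref{Sec4} we transfer them to the other spaces, prove the two theorems, and comment on their hypotheses.

\section{Main properties of unipotent representations of $\F_2$}\label{Sec2}

Fix $p\in[1,\infty)$. All spaces in this section are complex and finite-dimensional. Direct sums are $\ell_p$-sums and $\ell_p^d\otimes\ell_p^{d'}=\ell_p^{dd'}$, so that $\|A\otimes B\|\le\|A\|\,\|B\|$. Changing the norm of a space $K$ changes that of $K\oplus\ell_p^d$ by a factor which does not depend on $d$.

Let $a_1,a_2$ be the generators of $\F_2$. A representation $\pi$ is the same thing as a pair of invertible operators $\pi(a_1),\pi(a_2)$. The trivial representation on any space is denoted by $\one$. We call $\pi$ \emph{unipotent} if, in some basis, its matrices are lower triangular with ones on the diagonal. A block triangular representation with unipotent diagonal blocks is unipotent. Two representations are \emph{$\eps$-close} if $\|\pi(a_s)-\pi'(a_s)\|\le\eps$ for $s=1,2$. We put $\partial(z)=z-z^{-1}$, and we shall often use the following fact.
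\begin{itemize}
\item[$(*)$] Let $w\in\F_2$, and let $f$ be a Laurent polynomial or the exponential of one. On the representations with $\|\pi(a_s)^{\pm1}\|\le C$, the map $\pi\mapsto f(\pi(w))$ is uniformly continuous, with a modulus which does not depend on the space.
\end{itemize}

Our first two lemmas are elementary $\ell_p$ versions of the approximation of normal operators by nilpotent ones \cite{H}.

\begin{lemma}\label{LemU}
For every $\eta>0$ there are $d\ge1$, a nilpotent operator $U$ on $\C\oplus\ell_p^d$ and an operator $U'$ on $\ell_p^d$ such that $\|U'\|\le4$ and $\|U-1\oplus U'\|\le\eta$.
\end{lemma}

\begin{proof}
Let $U$ be the matrix of multiplication by $z$ on $\C[z]/(z^{d+1})$ in the basis $f_0=1$, $f_j=s^{-1}2^{1-j}(z-1)z^{j-1}$, $1\le j\le d$, where $s=\eta/2$. Then
\[
Uf_0=f_0+sf_1,\quad Uf_j=2f_{j+1}\ \ (1\le j<d),\quad Uf_d=-s^{-1}2^{1-d}f_0-\sum_{j=1}^d2^{j-d}f_j .
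\]
The lower right block $U'$ has norm at most $4$. It suffices to take $d$ such that $s^{-1}2^{1-d}\le s$.
\end{proof}

\begin{lemma}\label{LemM}
Let $C\subseteq\C$ be connected, $\lambda,\mu\in C$ and $\eta>0$. On some $\ell_p^n$ there are a diagonal matrix $\Lambda$, with entries in $C$ and first entry $\lambda$, and a matrix $M$ with spectrum $\{\mu\}$, such that $\|M-\Lambda\|<\eta$.
\end{lemma}

\begin{proof}
This is clear if $\mu=\lambda$. By connectedness, it is enough to pass from $\mu$ to any $\mu'\in C$ with $|\mu-\mu'|<\eta/4$. Given $M$ and $\Lambda$ for $\mu$, consider on $\ell_p^n\otimes(\C\oplus\ell_p^d)$ the operator
\[
M'=(M-\mu I)\otimes(1\oplus0)+I\otimes\bigl(\mu'I+(\mu-\mu')U\bigr).
\]
Triangularizing $M$ shows that its spectrum is $\{\mu'\}$. By Lemma \ref{LemU}, it can be made arbitrarily close to $M\oplus(\mu'I+(\mu-\mu')I\otimes U')$. The distance from this operator to $\Lambda\oplus\mu'I$ is at most $\max(\|M-\Lambda\|,4|\mu-\mu'|)<\eta$.
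\end{proof}

If $w$ is a commutator and $\pi$ is unipotent, $\pi(w)$ need not be a single Jordan block. We shall attach a Jordan block to it by perturbing a corner entry, as for Kostant's cyclic element \cite{K}. Let $\pi$ be unipotent on $K$, triangular in the basis $e_1,\dots,e_q$, and let $E_{ij}$ be the matrix units. For $c_1,c_2\in\C$ and an indeterminate $u$, put
\[
\pi_u(a_s)=\pi(a_s)+c_suE_{1q},\qquad S=\sum_{i<q}E_{i+1,i}+uE_{1q}.
\]
Then $\pi_u$ is a representation over $\C[[u]]$, and $S^q=uI$. The matrices over $\C[[u]]$ which are lower triangular at $u=0$ are exactly the series $\sum_{k\ge0}\beta_kS^k$ with constant diagonal matrices $\beta_k$. We say that such a series has \emph{order $k$} if $\beta_k$ is invertible and the previous coefficients vanish. Conjugation by $S$ permutes diagonal entries cyclically, so orders add under multiplication.

We have $\pi_u(a_s)=I+\xi_sS+\cdots$, where the diagonal entries $\xi_s(i)$ are $c_s$ and the subdiagonal entries of $\pi(a_s)$. Let $w\ne1$. By Magnus's theorem \cite{M}, substituting $1+X_s$ for $a_s$ in $w$ gives a non-commutative power series $1+Q_w(X_1,X_2)+\cdots$, where $Q_w$ is non-zero and homogeneous of some degree $k=k(w)\ge1$. Hence
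\[
\partial(\pi_u(w))=2Q_w(\xi_1S,\xi_2S)+\cdots=2\beta S^k+\cdots .
\]
The $i$-th entry of $\beta$ is obtained from $Q_w$ by replacing each monomial $X_{s_1}\cdots X_{s_k}$ by $\xi_{s_1}(i)\xi_{s_2}(i-1)\cdots\xi_{s_k}(i-k+1)$, with indices modulo $q$. If $q>k$, this is a non-zero polynomial in the entries of $\xi_1$ and $\xi_2$.

Let $\Gamma\subseteq\F_2\setminus\{1\}$ be finite. We say that $\pi$, together with the basis and the numbers $c_1,c_2$, is \emph{$\Gamma$-regular} if $q$ is an odd prime and if, for each $w\in\Gamma$, $q>k(w)$ and $\partial(\pi_u(w))$ has order $k(w)$. We have just seen that if $q$ is an odd prime larger than all these $k(w)$, then $\pi$ becomes $\Gamma$-regular after an arbitrarily small change of its subdiagonal entries and a suitable choice of $c_1,c_2$.

Suppose that $\pi$ is $\Gamma$-regular, and fix $w\in\Gamma$. For each odd $l\ge1$ not divisible by $q$, write $lk(w)=r+jq$ with $1\le r<q$. Then $u^{-j}\partial(\pi_u(w))^l$ has order $r$. Let $N_l$ be its value at $u=0$. The matrices $N_l$ commute with each other and with $\pi(w)$, and every $r$ occurs. Let $N=N_w$ be one of them with $r=1$. Then
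\[
N^iK=\operatorname{span}(e_{i+1},\dots,e_q)\qquad(i\ge0),
\]
so $N$ is a single nilpotent Jordan block and its commutant is $\C[N]$. In particular $N_l$ is the product of $N^r$ and an invertible element of $\C[N]$. We set
\[
\A_w=N\C[N],\qquad \PP_w=\{f(\pi(w));\ f\in\C[z],\ f(1)=0\}\subseteq\A_w .
\]
For $\bA=(A_1,\dots,A_D)\in\A_w^D$, we write $\|\bA\|=\max_i\|A_i\|$.

\begin{lemma}\label{LemSplit}
Let $\pi$ be $\Gamma$-regular on a normed space $K$, and let $D\ge1$ and $\eps>0$. There are unipotent representations $\pi^1,\dots,\pi^D$ on some $K\oplus\ell_p^d$, all $\eps$-close to $\pi\oplus\one$, and for each $w\in\Gamma$ a linear map $\bA\mapsto h_{w,\bA}$ from $\A_w^D$ to the odd polynomials, such that
\[
\bigl\|h_{w,\bA}\bigl(\partial(\pi^i(w))\bigr)-A_i\oplus0\bigr\|\le\eps\|\bA\|\qquad(1\le i\le D).
\]
\end{lemma}

\begin{proof}
Put $t_i=i/D$. For fixed $w$, the tuples $(t_i^jN_l)_{1\le i\le D}$, with $l$ and $j$ as above, span $\A_w^D$. Indeed, replacing $l$ by $l+2q$ preserves $r$ and adds $2k(w)$ to $j$. Since the numbers $t_i^{2k(w)}$ are distinct and non-zero, the Vandermonde determinant shows that the tuples with a given $r$ span $(N^r\C[N])^D$ modulo $(N^{r+1}\C[N])^D$. So it suffices to treat finitely many pairs $(w,l)$, giving a basis of each $\A_w^D$, with arbitrary accuracy.

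Let $K'$ be the space $K$ with the norm $\|\sum x_ne_n\|'=\|(\kappa^nx_n)_n\|_p$. If $\kappa>0$ is small, the finitely many strictly lower triangular matrices $\pi(a_s)-I$ and $4^jN_l$ have norm as small as we like on $K'$. Fix such a $\kappa$. Take $U$ from Lemma \ref{LemU}, and identify $K\otimes(\C\oplus\C^d)$ with $K\oplus(K')^d$, which is isometric to $K\oplus\ell_p^{qd}$. For $\tau>0$, set
\[
\pi^i(a_s)=\pi(a_s)\otimes I+\tau t_ic_sE_{1q}\otimes U .
\]
Triangularizing $U$ shows that $\pi^i$ is unipotent. As $\tau\to0$, $\pi^i(a_s)$ tends to $\pi(a_s)\otimes I$, which is close to $\pi(a_s)\oplus I$ by the choice of $\kappa$.

The representation $\pi^i$ is obtained from $\pi_u$ by substituting the nilpotent matrix $\tau t_iU$ for $u$. Consequently
\[
\tau^{-j}\partial(\pi^i(w))^l\longrightarrow N_l\otimes(t_iU)^j\qquad(\tau\to0).
\]
If the number $\eta$ in Lemma \ref{LemU} is small, the limit is close to $t_i^jN_l\oplus(N_l\otimes(t_iU')^j)$. The second summand has norm at most $4^j\|N_l\|'$. Choosing $\kappa$, then $\eta$, then $\tau$, we can therefore use the odd polynomial $\tau^{-j}z^l$ for the tuple $(t_i^jN_l)_i$.
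\end{proof}

The next lemma turns these odd polynomials into powers.

\begin{lemma}\label{LemPower}
Let $\pi$ be unipotent on a normed space $K$, let $w\neq1$, let $h$ be an odd polynomial and let $\eps>0$. For every sufficiently large $m$ there are a unipotent representation $\pi'$ on some $K\oplus\ell_p^d$, $\eps$-close to $\pi\oplus\one$, and an operator $B$ on $\ell_p^d$ with $\|B\|\le10$, such that
\[
\bigl\|\pi'(w)^m-\exp h\bigl(\partial(\pi(w))\bigr)\oplus B\bigr\|\le\eps .
\]
\end{lemma}

\begin{proof}
The group $SU(2)$ contains a copy of $\F_2$ (see \cite[Chapter 2]{Wa}), with generators $\exp Y_1$, $\exp Y_2$, where $Y_s\in\mathfrak{su}(2)$. For $v\in\C$, define a representation on $\ell_p^2$ by $\sigma_v(a_s)=\exp(vY_s)$. The trace of $\sigma_v(w)$ is an entire function of $v$, which equals $2$ at $v=0$ but not at $v=1$. So on some interval $(0,v_0)$ the eigenvalues of $\sigma_v(w)$ are $\exp(\pm i\alpha(v))$, where $\alpha$ is real-analytic, $\alpha'>0$, $0<\alpha<\pi/2$ and $\alpha(0^+)=0$.

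Let $e_1,\dots,e_q$ triangularize $\pi$. Identify $K\oplus\ell_p^q$ with a sum of $q$ planes, $e_j$ being the first basis vector of the $j$-th plane. For $\mathbf v\in\C^q$, put
\[
\pi_{\mathbf v}(a_s)=\bigl((\pi(a_s)-I)\oplus0\bigr)+\bigoplus_{j=1}^q\sigma_{v_j}(a_s).
\]
This is block triangular with diagonal blocks $\sigma_{v_j}$, and $\pi_{\mathbf 0}=\pi\oplus\one$. Fix distinct $u_1,\dots,u_q\in(0,v_0)$ so small that $|h(2i\sin\alpha(u_j))|<1$ and that the following holds. For $\mathbf v$ near $(u_j)$, $\pi_{\mathbf v}$ is $\eps/2$-close to $\pi\oplus\one$, and $\exp h(\partial(\pi_{\mathbf v}(w)))$ is within $\eps/2$ of $\exp h(\partial(\pi(w)))\oplus I$. Moreover, $\sigma_v$ is $\eps/2$-close to $\one$ for $|v|\le2\max u_j$. The function $\alpha$ extends biholomorphically to a neighbourhood of each $u_j$.

As $m\to\infty$, the function $\zeta\mapsto\zeta+\frac imh(2i\sin\zeta)$ tends to the identity locally uniformly. By Rouch\'e's theorem, for large $m$ it takes a value in $\frac{2\pi}m\Z$ at a point $\alpha(v_j)$, where $v_j\to u_j$ as $m\to\infty$. Then $|\operatorname{Im}\alpha(v_j)|\le1/m$. Since $h$ is odd, both numbers $z=\exp(\pm i\alpha(v_j))$ satisfy $z^m=\exp h(\partial(z))$. For large $m$ these are $2q$ distinct eigenvalues of $\pi_{\mathbf v}(w)$, and so
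\[
\pi_{\mathbf v}(w)^m=\exp h\bigl(\partial(\pi_{\mathbf v}(w))\bigr).
\]

Join $0$ to $v_j$ by a path $C_j$ which follows the real axis and then, near $u_j$, the inverse image under $\alpha$ of the segment $[\operatorname{Re}\alpha(v_j),\alpha(v_j)]$. On the real part of $C_j$, the matrix $\sigma_v(w)^m$ is unitary, so it has norm at most $\sqrt2$ on $\ell_p^2$. On the other part, its eigenvalues have modulus at most $\exp1$. For large $m$, the two spectral projections of $\sigma_v(w)$ have norm at most $3/2$ there, since they are close to orthogonal projections. Thus $\|\sigma_v(w)^m\|\le10$ on $C_j$.

Fix $m$. Lemma \ref{LemM} gives nilpotent matrices $M_j$, arbitrarily close to diagonal matrices $\Lambda_j$ with entries in $C_j$ and first entry $v_j$. Define
\[
\pi'(a_s)=\bigl((\pi(a_s)-I)\oplus0\bigr)+\bigoplus_{j=1}^q\exp(Y_s\otimes M_j),
\]
where $e_j$ is again the first basis vector of the $j$-th summand. This representation is block triangular with unipotent diagonal blocks. Replacing each $M_j$ by $\Lambda_j$ turns it into the direct sum of $\pi_{\mathbf v}$ and of representations $\sigma_v$, $v\in\bigcup_jC_j$. We conclude by $(*)$, $B$ being the direct sum of the identity of $\ell_p^q$ and of the corresponding matrices $\sigma_v(w)^m$.
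\end{proof}

To prescribe the spectrum we need one more observation.

\begin{lemma}\label{LemDisc}
Let $f$ be a polynomial with $f(1)=0$, and let $r\ge1$. There are polynomials $g_n$, depending linearly on $f$, such that $(z-1)^r$ divides $g_n-f$ and $g_n\to0$ uniformly on $\overline\D$.
\end{lemma}

\begin{proof}
Take $g_n=f\cdot(1-(1-\varphi^n)^r)$ with $\varphi(z)=(1+z)/2$. On $\overline\D$ we have $|g_n|\le2^r|f|\,|\varphi|^n$, and $|\varphi|<1$ except at the point $1$, where $f$ vanishes.
\end{proof}

From now on we treat two cases simultaneously.
\begin{itemize}
\item[] \emph{Case I.} $W=\F_2\setminus\{1\}$ and $\Sigma=\{1\}$.
\item[] \emph{Case II.} $W=\{a_1\}$, and $\Sigma$ is a compact connected set with $1\in\Sigma\subseteq\overline\D$.
\end{itemize}
The following proposition is the induction step of the construction. In it, the norm of $K^D\oplus\ell_p^d$ is normalized as follows:
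\begin{equation}\label{norm}
\|(v_1,\dots,v_D;y)\|^p=\frac1D\sum_{i=1}^D\|v_i\|^p+\|y\|^p .
\end{equation}

\begin{proposition}\label{PropStep}
Let $\Gamma\subseteq\Gamma'\subseteq W$ be finite sets, and let $\pi$ be $\Gamma$-regular on $K$. Let $D\ge2$, $w_0\in\Gamma$, $A_0\in\A_{w_0}$, $\lambda\in\Sigma$ and $\eps>0$. There is a $\Gamma'$-regular representation $\pi'$ on some $K'=K^D\oplus\ell_p^d$, with associated $N'_w$ and $\PP'_w$, such that:
\begin{enumerate}
\item[(a)] $\|\pi'(w)-\pi(w)^{\oplus D}\oplus\theta\|\le\eps$ for all $w\in\Gamma$, where $\theta$ is a diagonal matrix whose entries lie in $\Sigma$ and include $\lambda$ and $1$;
\item[(b)] for each $w\in\Gamma$ there is a linear map $\Phi_w:\A_w^D\to\PP'_w$ such that
\[
\|\Phi_w(\bA)-A_1\oplus\dots\oplus A_D\oplus0\|\le\eps\|\bA\|;
\]
\item[(c)] $\|\pi'(w_0)^m-(I+A_0)^{\oplus D}\oplus B\|\le\eps$ for some $m\ge1$ and some $B$ with $\|B\|\le10$;
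\item[(d)] for each $w\in\Gamma'$ and $i<D$ there is $j$ such that $v_i=0$ for all $v\in(N'_w)^jK'$, while the $(i+1)$-th copy of $K$ is contained in $(N'_w)^{2j}K'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We make four successive choices, each with an accuracy as good as the previous choices require.

First, apply Lemma \ref{LemSplit}. Let $h$ be the polynomial attached to $w_0$ and to the constant tuple with entries $\log(I+A_0)\in\A_{w_0}$. Then $\exp h(\partial(\pi^i(w_0)))$ is close to $(I+A_0)\oplus I$.

Second, apply Lemma \ref{LemPower} to each $\pi^i$, with $w_0$, $h$ and a common $m$. This gives unipotent representations $\tilde\pi^i$. By $(*)$, and since $h_{w,\bA}(0)=0$, the estimates of Lemma \ref{LemSplit} hold for the $\tilde\pi^i$ with twice the error. We multiply the norms of their spaces by $D^{-1/p}$, in accordance with \eqref{norm}. Take a Taylor polynomial of $h_{w,\bA}\circ\partial$ at $1$ and apply Lemma \ref{LemDisc}. We get polynomials $f_{w,\bA}$, linear in $\bA$, vanishing at $1$, as small as we like on $\overline\D$ for $\|\bA\|\le1$, and such that
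\[
f_{w,\bA}(\tilde\pi^i(w))=h_{w,\bA}\bigl(\partial(\tilde\pi^i(w))\bigr)\qquad(1\le i\le D).
\]

Third, take $M$ and $\Lambda$ from Lemma \ref{LemM}, with $C=\Sigma$, $\mu=1$ and the given $\lambda$. In Case I we take $M=\Lambda=1$. The representation $\nu$ defined by $\nu(a_1)=M$, $\nu(a_2)=I$ is unipotent. If $M$ is close enough to $\Lambda$, then for $w\in\Gamma$ the matrix $\nu(w)$ is close to $\Lambda$, the matrices $f_{w,\bA}(\nu(w))$ are small, and $\|\nu(w_0)^m\|\le2$. Consider
\[
\tilde\pi^1\oplus\one\oplus\tilde\pi^2\oplus\one\oplus\dots\oplus\tilde\pi^D\oplus\nu\oplus\one .
\]
Each trivial summand except the last has the same dimension as the sum of all the summands preceding it. The last one is non-zero and makes the total dimension an odd prime larger than $\max_{w\in\Gamma'}k(w)$. This representation satisfies (a), (b) and (c) with $\eps/2$, where $\Phi_w(\bA)$ is $f_{w,\bA}$ evaluated at the image of $w$.

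Fourth, concatenate triangularizing bases of the summands, in the order displayed, and change the subdiagonal entries so as to obtain a $\Gamma'$-regular representation $\pi'$. If the change is small, (a), (b) and (c) hold, with $\Phi_w(\bA)=f_{w,\bA}(\pi'(w))$. Finally, $(N'_w)^jK'$ is spanned by the basis vectors of index greater than $j$. So (d) holds with $j$ equal to the total dimension of the summands up to and including $\tilde\pi^i$.
\end{proof}

The factor $2$ in (d) is there for the next lemma, which is in the spirit of Whitney's theorem on ideals of differentiable functions \cite{Wh}. For a map $G$ between normed spaces, let $\Lip(G)$ be its Lipschitz constant and let $\|G\|_{\Lip}=\sup\|G\|+\Lip(G)$. This norm is submultiplicative. Throughout, $\chi(s)=\min(1,\max(0,2-s))$.

\begin{lemma}\label{LemDiv}
Let $N$ be a single nilpotent Jordan block on a normed space $K$. Let $j\ge0$ and $c\in N^{2j}K$, and let $\psi:K\to\mathbb R$ be Lipschitz, with compact support disjoint from $N^jK$. For every $\eta>0$ there is a compactly supported Lipschitz map $F:K\to N\C[N]$ such that
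\[
\|v\mapsto F(v)v-\psi(v)c\|_{\Lip}\le\eta .
\]
\end{lemma}

\begin{proof}
Identify $K$ and $\C[N]$ with $\C[t]/(t^q)$, and $N$ with $t$. We argue by induction on $j$. If $j=0$ then $\psi=0$, and if $j\ge q$ then $c=0$. Assume the result for some $j<q$, and let $\psi$ and $c$ satisfy the hypotheses for $j+1$. Write $c=t^{2j}c'$ with $c'\in tK$. Write $v=v'+t^jv''$, where $\deg v'<j$ and $\deg v''<q-j$, and put $\chi_s(v)=\chi(\|v'\|/s)$.

At the points of the support of $\psi$ where $v'=0$, the element $v''$ is invertible. By compactness, there is $s_0>0$ such that $v''$ is invertible on the support of $\psi\chi_{s_0}$. So $H=\psi\chi_{s_0}c'(v'')^{-2}$, extended by zero, is a compactly supported Lipschitz map into $tK$. For $s\le s_0/2$, put $F_1(v)=\chi_s(v)H(v)(t^jv''-v')$. Then
\[
F_1(v)v=\chi_s(v)\psi(v)c-H(v)\,\chi_s(v)(v')^2 .
\]
Since $\|v\mapsto\chi_s(v)(v')^2\|_{\Lip}=O(s)$, the last term has norm at most $\eta/2$ for small $s$. The support of $(1-\chi_s)\psi$ is disjoint from $t^jK$. The induction hypothesis, applied to this function with $\eta/2$, gives a map $F_2$, and we take $F=F_1+F_2$.
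\end{proof}

\section{Construction of the operators on $\ell_p$ and $c_0$}\label{Sec3}

Let $\Q$ be the set of polynomials with coefficients in $\mathbb Q+i\mathbb Q$ which vanish at $1$.

\begin{proposition}\label{PropModel}
Let $E$ be the complex space $\ell_p$, $1\le p<\infty$, or $c_0$. In each of Cases I and II there are a space $X_0$ isomorphic to $E$, which is the $E$-sum of finite-dimensional spaces $\Delta_n$, $n\ge0$, and operators $T_w$, $w\in W$, on $X_0$, with the following properties. Here $P_n$ is the projection onto $\Delta_0\oplus\dots\oplus\Delta_n$.
\begin{enumerate}
\item[(P1)] The spectrum of $T_w$ is $\Sigma$. In Case I, $w\mapsto T_w$, with $T_1=I$, is a homomorphism.
\item[(P2)] For every $x\ne0$, the set $\{f(T_w)x;\ f\in\Q\}$ is dense in $X_0$.
\item[(P3)] For every $f\in\Q$ there are integers $m_k\ge1$ such that the operators $C_k=T_w^{m_k}-I-f(T_w)$ are uniformly bounded, and $\|C_kP_n\|+\|P_nC_k\|\to0$ as $k\to\infty$, for each $n$.
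\item[(P4)] There are $e_n\in\Delta_n$ and $e_n^*\in\Delta_n^*$, $n\ge1$, with $\|e_n\|=\|e_n^*\|=e_n^*(e_n)=1$, such that $\|(T_w-I)e_n\|+\|(T_w-I)^*e_n^*\|\to0$ for every $w\in W$.
\end{enumerate}
If $1<p<\infty$, the adjoints also satisfy \emph{(P2)} and \emph{(P3)}.
\end{proposition}

Properties (P2) and (P3) imply that $T_w$ is hypertransitive. Indeed, $C_k\to0$ strongly, so the closure of the orbit of $x$ contains all the vectors $x+f(T_w)x$, $f\in\Q$.

The idea behind (P2) is as follows. To send $x$ near a target $b$, we choose at each level $k$ an operator which depends on $P_kx$, in such a way that the image of $P_kx$ is a Lipschitz function of $P_kx$, with a constant independent of $k$. The increments of the image are then dominated by those of $x$, and such a domination survives when the increments are given geometric weights. This is the principle of the interpolation of Lipschitz maps \cite{P}.

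\begin{proof}[Proof of Proposition \ref{PropModel}]
We first take $E=\ell_p$.

\smallskip\noindent\emph{The tower.}
Let $\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ be non-empty finite sets with union $W$. Let $(\lambda_n)$ be a sequence in $\Sigma$ all of whose tails are dense in $\Sigma$, and let $D_n\ge4^{np}$ be integers. Start with a $\Gamma_0$-regular representation $\pi_0$ on some $K_0=\ell_p^{q_0}$. At step $n\ge1$ we shall construct a space
\[
K_n=K_{n-1}^{D_n}\oplus J_n,\qquad J_n=\ell_p^{d_n},
\]
normed by \eqref{norm}. We embed $K_{n-1}$ isometrically in $K_n$ by $v\mapsto(v,\dots,v;0)$. The average $(v_1,\dots,v_{D_n};y)\mapsto D_n^{-1}\sum v_i$ is a contractive projection onto $K_{n-1}$. Composing these maps, we get contractive projections $P_n$ from $\bigcup_kK_k$ onto $K_n$. A functional $\phi\in K_r^*$ is identified with $\phi\circ P_r$.

As soon as $K_r$ is constructed, fix countable dense subsets of $K_r$ and $K_r^*$. A \emph{task} is a quadruple $(w,f,b,\phi)$, where $w\in W$, $f\in\Q$, and $b$ and $\phi$ belong to these subsets for some $r$. Step $n$ treats one task $(w_n,f_n,b_n,\phi_n)$, with $w_n\in\Gamma_{n-1}$ and $r<n$, and we arrange that every task is treated infinitely often.

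At step $n$, apply Proposition \ref{PropStep} to $\pi_{n-1}$, with $\Gamma_{n-1}\subseteq\Gamma_n$, $D_n$, $w_n$, $A_0=f_n(\pi_{n-1}(w_n))$, $\lambda_n$, and a number $\eps_n$ to be specified below. Denote the results by $K_n$, $\pi_n$, $\theta_n$, $\Phi_{n,w}$ and $m_n$, and the algebras attached to $\pi_n$ by $\PP_{n,w}\subseteq\A_{n,w}$.

\smallskip\noindent\emph{The space.}
Put $P_{-1}=0$ and $\Delta_n=(P_n-P_{n-1})K_n$. Let $X_0$ be the completion of $\bigcup_nK_n$ for the norm
\[
\nx{x}=\Bigl(\sum_{n\ge0}2^{np}\|P_nx-P_{n-1}x\|^p\Bigr)^{1/p}.
\]
An unmarked norm of a vector still refers to the spaces $K_n$. Each $K_n$ is isometric to a space $\ell_p^{q_n}$, in which $\Delta_n$ is $2$-complemented. So $X_0$ is isomorphic to a complemented subspace of $\ell_p$, and hence to $\ell_p$ by Pe\l czy\'nski's theorem \cite[Theorem 2.a.3]{LT}. On $K_n$ we have $\frac12\|v\|\le\nx v\le2^{n+2}\|v\|$. Moreover, for any finite family of vectors $z_k\in K_k$,
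\begin{equation}\label{hardy}
\Bigl\|\sum_kz_k\Bigr\|_{X_0}\le4\Bigl(\sum_k2^{kp}\|z_k\|^p\Bigr)^{1/p}.
\end{equation}
This follows from Young's convolution inequality, because
\[
2^n\Bigl\|(P_n-P_{n-1})\sum_kz_k\Bigr\|\le2\sum_{k\ge n}2^{n-k}\,2^k\|z_k\|.
\]

Let $A$ be an operator on $K_n$, and let $(B_k)_{k>n}$ be a bounded sequence of operators on the spaces $J_k$. The recursion $A^{(n)}=A$, $A^{(k)}=(A^{(k-1)})^{\oplus D_k}\oplus B_k$ is compatible with the embeddings. It defines an operator $[A;(B_k)]$ on $X_0$ which commutes with $P_k$ for $k\ge n$, and
\begin{equation}\label{ext}
\|[A;(B_k)]\|\le\max\bigl(2^{n+3}\|A\|,\ \sup_k\|B_k\|\bigr).
\end{equation}
The map $(A,(B_k))\mapsto[A;(B_k)]$ is a unital algebra homomorphism. We put
\[
\widehat A=[A;(0)],\qquad T_{n,w}=[\pi_n(w);(\theta_k)_{k>n}].
\]
Since $\widehat A$ preserves each $\Delta_k$, $k>n$, with norm at most $\|A\|$ there,
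\begin{equation}\label{tail}
\nx{\widehat A(x-P_nx)}\le\|A\|\,\nx{x-P_nx}.
\end{equation}
By (a) and \eqref{ext}, $\|T_{n,w}-T_{n-1,w}\|\le2^{n+3}\eps_n$ for $w\in\Gamma_{n-1}$.

\smallskip\noindent\emph{The Lipschitz maps.}
Write $\chi_k(v)=\chi(2^{-k}\|v\|)$ for $v\in K_k$. Right after step $n$, define $\Psi_n:K_n\to K_n$ by
\[
\Psi_n(v)=\chi_n(v)\bigl(0,\psi(v_1)b_n,\dots,\psi(v_{D_n-1})b_n;0\bigr),\qquad\psi=1-\chi(|\phi_n|).
\]
Then $\sup\|\Psi_n\|\le\|b_n\|$ and $\Lip(\Psi_n)\le\|\phi_n\|\,\|b_n\|+2^{-n}\|b_n\|$. The function $\chi_n(v)\psi(v_i)$ has compact support disjoint from $\{v_i=0\}$. By (d), Lemma \ref{LemDiv} applies to each of the $D_n-1$ components of $\Psi_n$. Adding the results, we get a compactly supported Lipschitz map $F_{n,n}:K_n\to\A_{n,w_n}$ such that $G_{n,n}(v)=F_{n,n}(v)v$ satisfies
\begin{equation}\label{start}
\|G_{n,n}-\Psi_n\|_{\Lip}\le4^{-n}.
\end{equation}
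After each later step $k>n$, define compactly supported Lipschitz maps on $K_k$ by
\[
F_{n,k}(v)=\chi_k(v)\,\Phi_{k,w_n}\bigl(F_{n,k-1}(v_1),\dots,F_{n,k-1}(v_{D_k})\bigr),\qquad G_{n,k}(v)=F_{n,k}(v)v .
\]
The map $F_{n,k}$ takes its values in $\PP_{k,w_n}$.

\smallskip\noindent\emph{Choice of the parameters.}
Put $\gamma_0=1$. After step $n\ge1$, use Lemma \ref{LemDisc} to choose, for each $w\in\Gamma_n$, a linear map $A\mapsto g_A$ from $\PP_{n,w}$ to the polynomials vanishing at $1$, such that $g_A(\pi_n(w))=A$ and $\sup_{\overline\D}|g_A|\le2^{-n}\|A\|$. By \eqref{ext}, $\|g_A(T_{n,w})-\widehat A\|\le2^{-n}\|A\|$. Choose $\gamma_n\in(0,2^{-n}]$ so small that, for $w\in\Gamma_n$, any operator $T$ with $\|T-T_{n,w}\|\le\gamma_n$ satisfies:
\begin{enumerate}
\item[(i)] $\|g_A(T)-\widehat A\|\le2^{1-n}\|A\|$ for all $A\in\PP_{n,w}$;
\item[(ii)] $\|T^{m_n}-T_{n,w}^{m_n}\|\le2^{-n}$;
\item[(iii)] $T-zI$ is invertible whenever $\operatorname{dist}(z,\Sigma)\ge1/n$.
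\end{enumerate}
This choice depends only on the first $n$ steps. Indeed, whatever the later steps are, \eqref{ext} bounds $\|T_{n,w}\|$ by $2^{n+3}\|\pi_n(w)\|+1$, and it bounds the resolvents in (iii) by $2^{n+3}\sup_{|z-1|\ge1/n}\|(\pi_n(w)-zI)^{-1}\|+n$.

Before step $k$, choose $\eps_k>0$ such that
\begin{gather}
2^{k+3}\eps_k\le2^{n-k}\gamma_n\qquad(0\le n<k),\label{c1}\\
2^{k+3}D_k\,\eps_k\,\|F_{n,k-1}\|_{\Lip}\le4^{-k}\qquad(1\le n<k).\label{c2}
\end{gather}
This completes the construction. By \eqref{c1}, $T_{n,w}$ converges in norm to an operator $T_w$, and $\|T_w-T_{n,w}\|\le\gamma_n$ for $w\in\Gamma_n$.

\smallskip\noindent\emph{Proof of \emph{(P1)} and \emph{(P4)}.}
By (iii), the spectrum of $T_w$ is contained in $\Sigma$. Each $\lambda_k$, $k>n$, is an eigenvalue of $T_{n,w}$, so every point of $\Sigma$ is an approximate eigenvalue of $T_w$. In Case I we have $\theta_k=I$, so each map $w\mapsto T_{n,w}$ is a homomorphism, and so is their limit.

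Choose a coordinate of $J_n$ at which $\theta_n$ has the entry $1$. Let $e_n$ be $2^{-n}$ times the corresponding basis vector, and let $e_n^*$ be $2^n$ times the corresponding coordinate functional on $K_n$. They are fixed by $T_{n-1,w}$ and by its adjoint respectively, and (P4) follows.

\smallskip\noindent\emph{Proof of \emph{(P3)}.}
Let $n$ run through the steps at which $w_n=w$ and $f_n=f$. By (c), (ii) and \eqref{ext}, $T_w^{m_n}$ is within $2^{n+3}\eps_n+2^{-n}$ of
\[
\bigl[I+f(\pi_{n-1}(w));\ (B,\theta_{n+1}^{m_n},\theta_{n+2}^{m_n},\dots)\bigr],\qquad\|B\|\le10 .
\]
The difference between this operator and $I+f(T_{n-1,w})$ is of the form $[0;(B_k)_{k\ge n}]$. It has norm at most $11+\sup_\Sigma|f|$, and its products with $P_{n-1}$ on both sides vanish. Since $f(T_{n-1,w})\to f(T_w)$ in norm, this proves (P3).

\smallskip\noindent\emph{Proof of \emph{(P2)}.}
Fix $w\in W$ and $x\ne0$, and put $x_k=P_kx$. Let $Z$ be the closure of $\{f(T_w)x;\ f\in\Q\}$. Let $b$ belong to the chosen dense subset of $K_r$, where $r$ is so large that $x_r\ne0$. Such vectors $b$ are dense in $X_0$, so it suffices to show that $b\in Z$. Choose $\phi$ in the dense subset of $K_r^*$ with $|\phi(x_r)|\ge2$. Let $n$ be a step at which $(w_n,b_n,\phi_n)=(w,b,\phi)$, so large that $2\nx x\le2^n$. Then $\|x_k\|\le2^n$ for all $k$. Write $F_k$ and $G_k$ for $F_{n,k}$ and $G_{n,k}$.

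For $k>n$ we have
\begin{equation}\label{rec}
G_k(v)=\chi_k(v)\bigl(G_{k-1}(v_1),\dots,G_{k-1}(v_{D_k});0\bigr)+R_k(v)\,\chi_k(v)v,
\end{equation}
where $R_k(v)$ is the error in (b) for the tuple $(F_{k-1}(v_i))_i$. This error is linear in the tuple, and $\|v_i\|\le D_k\|v\|$, so $\|R_k\|_{\Lip}\le\eps_kD_k\|F_{k-1}\|_{\Lip}$. Also $\|v\mapsto\chi_k(v)v\|_{\Lip}\le2^{k+3}$. By \eqref{c2}, the last term of \eqref{rec} has $\|\cdot\|_{\Lip}$-norm at most $4^{-k}$. Together with \eqref{start}, this gives $\sup\|G_k\|\le\|b\|+1$ for all $k\ge n$. By \eqref{norm}, it then gives
\[
\Lip(G_k)\le\Lip(G_{k-1})+2^{-k}(\|b\|+1)+4^{-k}\qquad(k>n).
\]
Therefore
\[
\Lip(G_k)\le L:=\|\phi\|\,\|b\|+\|b\|+2\qquad(k\ge n),
\]
and $L$ depends neither on $k$ nor on $n$.

Put $y_{n-1}=b$ and $y_k=G_k(x_k)$ for $k\ge n$. If $k>n$, then \eqref{rec} at the point $x_{k-1}=(x_{k-1},\dots,x_{k-1};0)$ gives $\|G_k(x_{k-1})-y_{k-1}\|\le4^{-k}$. For $k=n$, we have $\Psi_n(x_{n-1})=(0,b,\dots,b;0)$, which is at distance $D_n^{-1/p}\|b\|\le4^{-n}\|b\|$ from $b$. Hence, for all $k\ge n$,
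\[
\|y_k-y_{k-1}\|\le L\|x_k-x_{k-1}\|+(1+\|b\|)4^{-k}.
\]
By \eqref{hardy},
\begin{equation}\label{main}
\nx{y_k-b}\le4L\nx{x-x_{n-1}}+8(1+\|b\|)2^{-n}\qquad(k\ge n).
\end{equation}

For $k>n$, put $A_k=F_k(x_k)\in\PP_{k,w}$. By (b), $\sup\|F_k\|\le(1+\eps_k)\sup\|F_{k-1}\|$, so the norms $\|A_k\|$ are bounded as $k\to\infty$, with $n$ fixed. Since $\widehat{A_k}x_k=y_k$, it follows from (i) and \eqref{tail} that
\[
\nx{g_{A_k}(T_w)x-y_k}\le\|A_k\|\bigl(2^{1-k}\nx x+\nx{x-x_k}\bigr)\longrightarrow0 .
\]
So the distance from $b$ to $Z$ is at most the right-hand side of \eqref{main}. As $n$ can be taken arbitrarily large, $b\in Z$.

\smallskip\noindent\emph{Adjoints, and the space $c_0$.}
Let $X_0^\#$ be the closure of $\bigcup_nP_n^*X_0^*$ in $X_0^*$. If $p>1$, it is all of $X_0^*$. If $p=1$, it is the $c_0$-sum of the spaces $\Delta_n^*$, which is isomorphic to a complemented subspace of $c_0$, and hence to $c_0$ \cite[Theorem 2.a.3]{LT}. In both cases the dual of $X_0^\#$ is $X_0$. The operators $T_{n,w}^*$ preserve $X_0^\#$, and hence so does $T_w^*$.

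By the Hahn--Banach theorem, (P2) says that for all non-zero $x\in X_0$ and $y\in X_0^\#$ there is $f\in\Q$ with $y(f(T_w)x)\ne0$. This statement is symmetric in $x$ and $y$, and (P3) and (P4) are symmetric as well. So all the properties hold on $X_0^\#$, for the operators $T_{w^{-1}}^*$ in Case I and for $T_{a_1}^*$ in Case II.
\end{proof}

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}\label{Sec4}

For the complex spaces $\ell_p$ and $c_0$, Theorem \ref{Th1}, including the statement on adjoints, is contained in Case I of Proposition \ref{PropModel}. To reach the other spaces, we replace the span of a sparse subsequence of the vectors $e_n$ by an arbitrary separable space.

\begin{lemma}\label{LemTransfer}
Let $X$ be as in Theorem \ref{Th1}. In each of Cases I and II there are hypertransitive operators $T'_w$, $w\in W$, on $X$. In Case I they define a homomorphism from $\F_2$ to $GL(X)$. If $X$ is complex, they have spectrum $\Sigma$.
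\end{lemma}

\begin{proof}
A copy of $c_0$ in a separable space is complemented \cite[Theorem 2.f.5]{LT}. So $X$ is isomorphic to $E\oplus Z$, where $E$ is $\ell_p$ or $c_0$. Since $E\simeq E\oplus E$, we may suppose that $Z$ is infinite-dimensional. Take $X_0$ and $T_w$ from Proposition \ref{PropModel}. If $X$ is real, we regard $X_0$ as a real space, which is isomorphic to the real space $E$, and we replace each $e_n^*$ by its real part. Let $(z_j,z_j^*)_{j\ge1}$ be a biorthogonal system in $Z$ such that the $z_j$ span a dense subspace and the $z_j^*$ separate points \cite[Section 1.f]{LT}, normalized so that $\|z_j^*\|\le2^{-j}$.

We consider countably many arrays $(\alpha_{k,n})$ of non-negative numbers. For each $w\in W$ and $f\in\Q$, we take $\alpha_{k,n}=\|C_k^*e_n^*\|$, with $C_k$ as in (P3). Next, fix a countable set which is dense in each space $P_nX_0$. For each $w\in W$ and each $b$ in this set, (P2) gives vectors $v_k$ such that $r_k=(T_w-I)v_k-b\to0$, and we take $\alpha_{k,n}=|e_n^*(r_k)|$. All these arrays tend to $0$ in each index when the other index is fixed. For the first kind this follows from (P3) and (P4), since $C_k$ is $T_w-I$ times a polynomial in $T_w$.

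We claim that there are $n_1<n_2<\cdots$ such that, for each $w$ and each array,
\begin{equation}\label{sub}
\sum_j\|z_j\|\,\|(T_w-I)^*e_{n_j}^*\|<\infty,\qquad\liminf_{k\to\infty}\sum_j\|z_j\|\,\alpha_{k,n_j}=0 .
\end{equation}
List the arrays so that each appears infinitely often. Once $n_1,\dots,n_i$ are chosen, take $k_i\ge i$ such that $\sum_{j\le i}\|z_j\|\alpha_{k_i,n_j}\le2^{-i}$ for the $i$-th array. Then require that $\|z_j\|\alpha_{k_i,n_j}\le2^{-j}$ for all $j>i$. Require also that $\|z_j\|\,\|(T_w-I)^*e^*_{n_j}\|\le2^{-j}$ for the first $j$ elements $w$ of $W$. Each $n_j$ is subject to finitely many conditions, which hold when it is large. This proves the claim.

The space $X_0'=\bigcap_j\ker e_{n_j}^*$ is infinite-dimensional and complemented in $X_0$, so it is isomorphic to $E$. We may therefore assume that $X=X_0'\oplus Z$. Define a bounded injective operator $\iota:X\to X_0$ by
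\[
\iota(x',z)=x'+\sum_jz_j^*(z)e_{n_j}.
\]
Any $x\in X_0$ for which the following series converges belongs to the range of $\iota$, and
\begin{equation}\label{inv}
\|\iota^{-1}x\|_X\le2\nx x+\sum_j\|z_j\|\,|e_{n_j}^*(x)| .
\end{equation}
By \eqref{sub}, $V_w=\iota^{-1}(T_w-I)$ is a bounded operator from $X_0$ to $X$. Its range is dense. Indeed, the vectors $\iota^{-1}b$, with $b$ as above, are dense in $X$, and $V_wv_k-\iota^{-1}b=\iota^{-1}r_k$ tends to $0$ along a subsequence by \eqref{sub} and \eqref{inv}.

Put $T'_w=I+V_w\iota$. Then $\iota T'_w=T_w\iota$, so in Case I these operators define a homomorphism. Let $x\in X$ be non-zero, and let $f=(z-1)g\in\Q$. We have
\[
(T'_w)^{m_k}x=x+V_w\,g(T_w)\iota x+\iota^{-1}C_k\iota x .
\]
The last term tends to $0$ along a subsequence, by (P3), \eqref{sub} and \eqref{inv}. By (P2), the vectors $g(T_w)\iota x$ are dense in $X_0$. Since $V_w$ has dense range, $x$ is hypercyclic for $T'_w$.

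Finally, suppose that $X$ is complex. The operators $T'_w-I=V_w\iota$ and $T_w-I=\iota V_w$ have the same non-zero spectrum, so $\sigma(T'_w)\cup\{1\}=\Sigma$. As $\sigma(T'_w)$ is closed and non-empty and $\Sigma$ is connected, $\sigma(T'_w)=\Sigma$.
\end{proof}

Case I of this lemma completes the proof of Theorem \ref{Th1}. Corollary \ref{Cor} follows, since $L^p[0,1]$ contains a complemented copy of $\ell_p$ and $C[0,1]$ contains a copy of $c_0$.

\begin{proof}[Proof of Theorem \ref{Th2}]
Let $T$ be hypertransitive. Its spectrum is connected by the Riesz decomposition theorem, and its spectral radius is at least $1$ because it has unbounded orbits. If the spectral radius were larger than $1$, then $\sum_n\|T^n\|^{-1}$ would be finite. By a theorem of M\"uller and Vr\v sovsk\'y \cite{MV}, there would then be a vector $x$ with $\|T^nx\|\to\infty$, which is impossible. So the conditions are necessary.

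Conversely, let $\Sigma$ satisfy them, and let $\lambda\in\Sigma$ with $|\lambda|=1$. Case II of Lemma \ref{LemTransfer} gives a hypertransitive operator $T$ with spectrum $\bar\lambda\Sigma$. By the theorem of Le\'on-Saavedra and M\"uller \cite{LM}, $\lambda T$ has the same hypercyclic vectors as $T$, and its spectrum is $\Sigma$.
\end{proof}

Some hypothesis on the space is needed in Theorem \ref{Th1}. On the space of Argyros and Haydon \cite{AH}, every operator is a compact perturbation of a scalar, and so has a non-trivial invariant closed subspace. We do not know whether the theorem holds on every space with a symmetric basis.

Some hypothesis on the group is needed too. The theorem passes to all subgroups of $\F_2$, and so to all countable free groups, but it fails for the torsion-free group $\langle a,b\mid bab^{-1}=a^2\rangle$. There $a^n$ has word length $O(\log|n|)$, so in any representation on a complex Banach space the norms $\|\rho(a)^n\|$, $n\in\Z$, grow at most polynomially. By a theorem of Wermer \cite{We}, $\rho(a)$ then has a non-trivial invariant closed subspace. We leave open the problem of describing the countable groups which have a totally minimal linear action on the Hilbert space.

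\end{document}
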